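\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.5cm]{geometry}
\newcommand{\A}{\mathbb A}
\newcommand{\C}{\mathbb C}
\newcommand{\bs}{\backslash}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\title{The Standard $L$-function of Quasi-Split $E_6$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a Rankin--Selberg integral for the standard $L$-function, of degree $54$, of a globally generic cuspidal representation of the adjoint quasi-split group of type ${}^2E_6$. We deduce that this $L$-function is meromorphic, satisfies a functional equation, and has finitely many poles in $\re s\ge 1/2$. It lies outside the Langlands--Shahidi method.
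\end{abstract}

\section{Introduction}

In this paper we prove Langlands' conjecture on meromorphic continuation for the standard $L$-function of a generic cusp form on the outer form of $E_6$. Let $E/F$ be a quadratic extension of number fields, and let $G$ be the associated adjoint quasi-split group of type $E_6$. Let $V$ be a $27$-dimensional irreducible representation of $\widehat G$. For a Hecke character $\chi$ of $E$ put
$$r_\chi=\Ind_{\widehat G\times W_E}^{\widehat G\rtimes W_F}(V\otimes\chi),\qquad L^S(s,\pi\times\chi)=L^S(s,\pi,r_\chi).$$
The contragredient of $r_\chi$ is $r_{\chi^*}$, where $\chi^*(z)=\chi(\bar z)^{-1}$. After a shift in $s$, we may assume that $\chi$ is trivial on the diagonal $\mathbb R_{>0}$.

\begin{theorem}\label{main}
Let $\pi$ be a globally generic cuspidal automorphic representation of $G(\A_F)$, and let $S$ be a sufficiently large finite set of places.
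\begin{enumerate}
\item[(a)] $L^S(s,\pi\times\chi)$ has a meromorphic continuation to $\C$.
\item[(b)] In $\re s\ge1/2$ it has only finitely many poles, and they lie in $[1/2,3]$.
\item[(c)] We have
$$L^S(s,\pi\times\chi)=\gamma_\infty(s)\prod_{v\in S,\ v<\infty}\gamma_v(s)\cdot L^S(1-s,\pi\times\chi^*).$$
The factors $\gamma_\infty$ and $\gamma_v$ are defined by the local functional equations \eqref{lfe}, and depend on $\pi$ only through $\pi_\infty$ and $\pi_v$. For finite $v$, the factor $\gamma_v$ is rational in $q_v^{-s}$.
\end{enumerate}
\end{theorem}

For unramified data $\gamma_v$ is the expected quotient of $L$-factors. We do not identify the remaining $\gamma$-factors with Artin factors, and we do not treat non-generic $\pi$.

A group of type ${}^2E_6$ is not a factor of a proper Levi subgroup of any absolutely simple group, so the methods of Langlands \cite{La1} and Shahidi \cite{Sh} do not apply to it. The other quasi-split types with this property are $G_2$, $F_4$, $E_8$ and triality $D_4$. Integral representations were found for $G_2$ by Ginzburg \cite{G1}, for $F_4$ by Ginzburg and Rallis \cite{GR}, and for triality $D_4$ by Gan and Hundley \cite{GaH}, whose result is the closest to ours. As far as we know, ${}^2E_6$ and $E_8$ were the two types left untreated.

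We integrate a cusp form against the minimal representation of $G$ and a degenerate Eisenstein series. Integrals of this shape were used for split $E_6$ by Ginzburg \cite{G2} and by Ginzburg and Hundley \cite{GH1,GH2}. The parabolic subgroup in \cite{GH1} is not defined over $F$ for the outer form, and we use one of type $A_2\times A_1\times A_1$. The integral is unfolded in Theorem~\ref{unfold}, to an expression of the kind found in \cite{GH3}, and its unramified factors are computed in Theorem~\ref{unram}. Theorem~\ref{main} is deduced in Section~\ref{last}.

\section{The Groups}

Write $\A=\A_F$ and $[X]=X(F)\bs X(\A)$. Let $\eta$ be the quadratic character of $E/F$, and let $\sigma$ denote the Galois conjugation and the corresponding pinned automorphisms. Fix a Borel subgroup $B=TN$ of $G$. We number the absolute simple roots $\alpha_i$ and fundamental weights $\omega_i$ as in Bourbaki.

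The relative root system has type $F_4$. Its long simple roots $\beta_1,\beta_2$ are the restrictions of $\alpha_2,\alpha_4$. Its short simple roots $\beta_3,\beta_4$ are the restrictions of $\{\alpha_3,\alpha_5\}$ and $\{\alpha_1,\alpha_6\}$. We abbreviate $\delta=\sum n_i\beta_i$ to $n_1n_2n_3n_4$. The positive roots are
\begin{align*}
\text{long: }&1000,\ 0100,\ 1100,\ 0120,\ 1120,\ 1220,\ 0122,\ 1122,\ 1222,\ 1242,\ 1342,\ 2342,\\
\text{short: }&0010,\ 0001,\ 0110,\ 0011,\ 1110,\ 0111,\ 1111,\ 0121,\ 1121,\ 1221,\ 1231,\ 1232.
\end{align*}
For $H=\sum h_j\beta_j^\vee$ we have
\begin{equation}\label{pair}
\delta(H)=(2n_1-n_2)h_1+(2n_2-n_1-n_3)h_2+(2n_3-2n_2-n_4)h_3+(2n_4-n_3)h_4 .
\end{equation}
The root subgroup $N_\delta$ is $\mathbb G_a$ for long $\delta$ and $\Res_{E/F}\mathbb G_a$ for short $\delta$. Accordingly we view $\delta$ as a map from $T$ to $\mathbb G_m$ or to $\Res_{E/F}\mathbb G_m$. Fix a nontrivial character $\psi$ of $F\bs\A$. Let $\psi_\delta$ be the character $\psi$, respectively $\psi\circ\tr_{E/F}$, of $N_\delta(\A)$. We extend it trivially across other root subgroups whenever this gives a character.

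For $I\subset\{1,2,3,4\}$, let $Q_I=L_IU_I$ be the standard parabolic subgroup whose Levi factor has the simple roots $\beta_i$, $i\in I$. If $\Sigma$ is a set of roots orthogonal to these $\beta_i$, its members extend to $L_I$. We write $L_I^\Sigma$ for their common kernel and put $R(I,\Sigma)=L_I^\Sigma U_I$. Every set $\Sigma$ below comes from part of a basis of the absolute root lattice. Since $G$ is adjoint, the roots in $\Sigma$ take arbitrary independent nonzero rational values on $T(F)$.

Let $P=MU=Q_{124}$. The derived group of $M$ is isogenous to $SL_3\times\Res_{E/F}SL_2$. Let $U^{(j)}$ be generated by the $N_\delta$ with $n_3\ge j$. The four quotients $U^{(j)}/U^{(j+1)}$ have as rational points
$$F^3\otimes E^2,\qquad F^3\otimes\mathrm{Herm}_2(E),\qquad E^2,\qquad F^3 .$$
The weight $2\omega_3-\omega_5$ lies in the root lattice and defines a homomorphism $m:P\to\Res_{E/F}\mathbb G_m$. The modular character of $P$ is $|m|_E^5$.

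We write $w[i_1\dots i_r]$ for a product of relative simple reflections. The unfolding uses the following data.
\begin{center}\small
\begin{tabular}{c|c|c|c|c|c|c|c}
$j$&$w_j$&$\gamma_j$&$A_j$&$X_j$&$Y_j$&$Y_j'$&$\psi_j$\\\hline
0&&1242&$U^{(4)}$&&&&\\
1&$w[34]$&1220&$U_{123}N_{1220}$&$N_{1231}N_{1232}$&$N_{0010}N_{0011}$&$N_{0001}N_{0011}$&$\psi_{0001}$\\
2&$w[21]$&0120&$U_{23}N_{0120}$&$N_{0120}N_{1120}$&$N_{0100}N_{1100}$&$N_{1000}N_{1100}$&$\psi_{1000}$\\
3&$w[3]$&0100&$N$&$N_{0110}$&$N_{0010}$&$N_{0010}$&$1$\\
4&$w[4]$&&&&&$N_{0001}$&$\psi_{0001}$
\end{tabular}
\end{center}
Here $w_j\gamma_j=\gamma_{j-1}$, and $Y_j'$ corresponds to the positive roots made negative by $w_j$. We choose representatives $w_j\in G(F)$, adjusted by $T(F)$ so that they carry each $\psi_\delta$ to which they are applied below to $\psi_{w_j\delta}$. Put $w=w_1w_2w_3w_4$.

\subsection{The Minimal Representation}

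Let $\Pi=\otimes\Pi_v$ be the automorphic minimal representation of $G(\A)$; see \cite[\S14.3]{GS2} and \cite[\S2]{BHLS}. We use the following properties, for which we refer to \cite{GS1} and \cite[\S8]{GS2}.
\begin{enumerate}
\item[(M1)] Let $v$ be finite and $\gamma$ a long root. The twisted Jacquet module $(\Pi_v)_{N_\gamma,\psi_\gamma}$ is the irreducible representation of the Heisenberg group $\mathcal H_\gamma=\prod_{\langle\delta,\gamma^\vee\rangle\ge1}N_\delta$ with central character $\psi_\gamma$.
\item[(M2)] The nontrivial characters of $[U_{234}/N_{2342}]$ which occur in $\Pi$ lie in the orbit of a highest weight vector. Over $\bar F$ this is the cone of decomposable vectors in $\bigwedge^3\bar F^6$.
\item[(M3)] For almost all $v$, the representation $\Pi_v$ is spherical and embeds in the unnormalized induced representation $\Ind_{Q_{234}}^G\big((\eta|\cdot|^2)\circ\omega_2\big)$.
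\end{enumerate}
For $\theta\in\Pi$ and a unipotent group $A$, let $\theta^A$ be the constant term along $A$, and put
$$\theta^{A,\gamma}(g)=\int_{[A]}\theta(ag)\psi_\gamma(a)^{-1}da,\qquad \Theta_j=\theta^{A_j,\gamma_j}.$$

\begin{lemma}\label{inv}
Let $\gamma$ be a long root, and let $h$ be an $F$-rational cocharacter of $T$ with $\langle\gamma,h\rangle=0$. Put $U(h)=\prod_{\langle\delta,h\rangle>0}N_\delta$ and $A(\gamma,h)=N_\gamma(\mathcal H_\gamma\cap U(h))$. Suppose that either $A=A(\gamma,h)$, or $A\supset A(\gamma,h)$ and $U(h)$ normalizes $A$ and its character $\psi_\gamma$. Then $\theta^{A,\gamma}=\theta^{AU(h),\gamma}$.
\end{lemma}

\begin{proof}
Fix a finite place $v$. By (M1), the space $\Omega=(\Pi_v)_{A(\gamma,h),\psi_\gamma}$ is irreducible under the centralizer $\mathcal H^0$ of $h$ in $\mathcal H_\gamma$. Adjoin the root subgroups of $U(h)$ to $A(\gamma,h)$ one at a time, in decreasing lexicographic order of $(\langle\delta,h\rangle,\langle\delta,\gamma^\vee\rangle)$. We claim that this never changes $\Omega$.

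The next group $N_\delta$ normalizes the group already obtained and its character, so it acts on $\Omega$. Its commutators with $\mathcal H^0$ lie in root subgroups already adjoined. By Schur's lemma it acts through a character. This character is invariant under $h(F_v^\times)$, so it is trivial. This proves the claim.

Thus $\theta^{A,\gamma}$ is left invariant under $U(h)(F_v)$. In the second case it is also invariant under $U(h)(F)$, and strong approximation finishes the proof. In the first case we apply the same argument to each $N_\delta$ in turn.
\end{proof}

\begin{lemma}\label{steps}
For $j=1,2,3$ we have $\Theta_{j-1}(g)=\sum_{y\in Y_j(F)}\Theta_j(w_j^{-1}yg)$. Moreover $\Theta_3(w_4g)=\Theta_3(g)$.
\end{lemma}

\begin{proof}
Expand $\Theta_{j-1}$ along $X_j$. The commutator gives a perfect pairing $X_j\times Y_j\to N_{\gamma_{j-1}}$. Hence $Y_j(F)$ permutes the terms of the expansion simply transitively. The term of the trivial character is $\theta^{A,\gamma_j}(w_j^{-1}g)$, where $A=w_j^{-1}A_{j-1}X_jw_j$ is respectively
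$$N_{1220}N_{1221}N_{1231}N_{1342}N_{2342},\qquad U_{123}N_{0120}N_{1120}N_{1220},\qquad U_{23}N_{0100}N_{0110}.$$
Take $h$ with $\langle\delta,h\rangle=n_4$, $n_1+n_4$, $n_1+n_3+n_4$ respectively. We have $\langle\delta,\gamma_j^\vee\rangle=n_2-n_4$, $n_3-n_1-n_4$, $2n_2-n_1-n_3$. So the first group is $A(\gamma_1,h)$. The other two contain $A(\gamma_j,h)$, and $N$ normalizes them and their characters. Since $AU(h)=A_j$, Lemma~\ref{inv} gives the first assertion.

For $j=3$ the group $A(\gamma_3,h)$ is unchanged when $h$ is replaced by $w[4]h$. So $\Theta_3$ is invariant under $N_{\pm0001}(\A)$. It is also invariant under the kernel of $\beta_2$ in $T(F)$, hence under $w_4$.
\end{proof}

\begin{lemma}\label{expand}
Put $R_{0'}=R(\{2\},\{0120\})$ and $R_1=R(\{1,4\},\{1242\})$. Then
$$\theta(g)=\theta^U(g)+\sum_{p\in R_{0'}(F)\bs P(F)}\theta^{U^{(2)},0120}(pg)+\sum_{p\in R_1(F)\bs P(F)}\Theta_0(pg),$$
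and $\theta^{U^{(2)},0120}$ is left invariant under $U_{234}(\A)$.
\end{lemma}

\begin{proof}
Expand along $U^{(j)}/U^{(j+1)}$ for $j=4,3,2,1$ successively, each time continuing with the constant term. The nontrivial characters of $[U^{(4)}]$ form one orbit and give the last sum.

Let $\epsilon$ be a character which occurs for some $j\le3$. By (M2), its restriction to $U^{(j)}\cap U_{234}$ comes from a decomposable or zero vector which vanishes in degrees $n_3>j$. The component of degree $j$ of this vector is a limit of rescaled torus conjugates, so it too is decomposable or zero. The grading by $n_3-2$ is induced by a splitting of $\bar F^6$ into three planes of degrees $1,0,-1$. A homogeneous decomposable vector is a pure tensor in a single one of the resulting summands of $\bigwedge^3\bar F^6$.

For $j=1,3$ there are two such summands, and $\sigma$ interchanges them. So $\epsilon$ is trivial on $U^{(j)}\cap U_{234}$. The same holds for all its $M(F)$-conjugates, whence $\epsilon=1$.

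For $j=2$, regard $\epsilon$ as a linear map from $F^3$ to the dual of $\mathrm{Herm}_2(E)$. The same reasoning shows that on every plane it has rank at most one and isotropic image. If $\epsilon\ne1$, it therefore has rank one and isotropic image, and is $M(F)$-conjugate to $\psi_{0120}$.

For the last assertion apply Lemma~\ref{inv} with $\langle\delta,h\rangle=n_1$. A root with $n_1>0$ and $n_3-n_1-n_4=1$ has $n_3\ge2$, so $A(0120,h)\subset U^{(2)}$.
\end{proof}

The functional $\theta\mapsto\Theta_3(1)$ is nonzero. Otherwise the last two lemmas would make every $\theta$ left invariant under $U^{(4)}(\A)$, and $\Pi$ would be a character. By (M1), for finite $v$ the space of $(N,\psi_{0100})$-equivariant functionals on $\Pi_v$ has dimension at most one, because $\mathcal H_{0100}\cap N$ is a maximal abelian subgroup of $\mathcal H_{0100}$.

\section{The Global Integral}

Let $I(s,\chi)$ be the space of smooth functions on $G(\A)$ with
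$$f_s(pg)=\chi(m(p))\,|m(p)|_E^{s+2}f_s(g),\qquad p\in P(\A).$$
Its unitary axis is $\re s=1/2$. The Eisenstein series $\mathcal E(g,f_s)=\sum_{\gamma\in P(F)\bs G(F)}f_s(\gamma g)$ converges for $\re s>3$. Its meromorphic continuation and functional equation hold for smooth sections, continuously in the section and with uniform moderate growth \cite{Lap}. For $\varphi\in\pi$ and $\theta\in\Pi$ define
$$I(\varphi,\theta,f_s)=\int_{[G]}\varphi(g)\theta(g)\mathcal E(g,f_s)\,dg .$$
Since $\varphi$ is rapidly decreasing, this is meromorphic in $s$, and its poles are among those of $\mathcal E$.

For $\re s$ large put $f_0=f_s$, and for $1\le j\le4$ put
$$\Phi_j(g)=\sum_{y\in Y_j'(F)}f_{j-1}(w_jyg),\qquad f_j(g)=\int_{Y_j'(\A)}f_{j-1}(w_jyg)\psi_j(y)^{-1}dy .$$
These are dominated by parts of the Eisenstein series of $|f_s|$ and of its constant terms. The functions $f_1,f_2,f_3,f_4$ are equivariant on the left for
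$$(N,\psi_{0001}),\quad (N,\psi_{1000}\psi_{0001}),\quad (U_4,\psi_{1000}\psi_{0011}),\quad (N,\psi')$$
respectively, where $\psi'=\psi_{1000}\psi_{0010}\psi_{0001}$. The last of them is
$$f_s^*(g):=f_4(g)=\int_{(N\cap w^{-1}Nw)(\A)\bs N(\A)}f_s(wng)\psi'(n)^{-1}dn .$$
The unfolding passes through the integrals $I_i=\int_{R_i(F)\bs G(\A)}\varphi K_i\,dg$, where $R_i=R(I,\Sigma)$ and $K_i$ are as follows.
\begin{center}
\begin{tabular}{c|c|l|c|c|c}
$i$&$I$&$\Sigma$&$K_i$&$u_i$&$\mu=u_i^{-1}(2463)$\\\hline
$0$&$124$&$\emptyset$&$\theta f_0$&$1$&2463\\
$0'$&$2$&0120&$\theta^{U^{(2)},0120}f_0$&$1$&2463\\
1&$14$&1242&$\Theta_0f_0$&$1$&2463\\
2&$13$&1220&$\Theta_1\Phi_1$&$w_1$&2452\\
3&$1$&1220, 0001&$\Theta_1f_1$&$w_1$&2452\\
4&$2$&0120, 0001&$\Theta_2\Phi_2$&$w_1w_2$&1352\\
5&$\emptyset$&0120, 0001, 1000&$\Theta_2f_2$&$w_1w_2$&1352\\
6&$\emptyset$&0100, 0011, 1000&$\Theta_3\Phi_3$&$w_1w_2w_3$&1332\\
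7&$\emptyset$&0100, 0010, 1000&$\Theta_3\Phi_4$&$w$&1331\\
8&$\emptyset$&0100, 0010, 1000, 0001&$\Theta_3f_4$&$w$&1331
\end{tabular}
\end{center}

\subsection{Convergence}

\begin{lemma}\label{conv}
For $\re s$ large every $I_i$ converges absolutely, even when absolute values are taken inside the sums $\Phi_j$.
\end{lemma}

\begin{proof}
Write $g=ntk$, and let $H=\sum h_j\beta_j^\vee$ be the image of $t$ under the logarithm map. By reduction theory for $L_I$, it suffices to integrate over $n\in[N]$ and over $t\in T^\Sigma(F)\bs T(\A)$ with $\beta_l(H)$ bounded below for $l\in I$. Write $x_+=\max(x,0)$.

Each $h_j$ is at most a constant plus its value at a $G(F)$-translate of $g$ in a Siegel set. Rapid decay therefore gives $|\varphi(g)|\ll_r\exp(-r\sum(h_j)_+)$ for all $r$. The coefficient of $\theta$ is $O(e^{C|H|})$. The integral over $[N]$ of the absolute value of the remaining factor is at most the intertwining integral of $|f_s|$ attached to $u_i$. This is $O(e^{C|H|+2\re(s)\mu(H)})$. The same bounds hold for all derivatives, with $C$ independent of $s$ and $r$.

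The coefficient of $\theta$ is equivariant for the first root of $\Sigma$, and the remaining factor is equivariant for the other roots of $\Sigma$. So for $\delta\in\Sigma$, smoothness bounds the finite part of $\delta(t)$ and gives rapid decay in its archimedean part. After integration over the fibres of $t\mapsto H$, we are left with
$$\int\exp\Big(C'|H|+2\re(s)\mu(H)-r\sum_j(h_j)_+-r\sum_{\delta\in\Sigma}\delta(H)_+\Big)dH .$$
This converges for $\re s$ large, and then $r$ large, provided that $\mu<0$ at all nonzero points of the cone
$$h_j\le0\ \ (1\le j\le4),\qquad \beta_l(H)\ge0\ \ (l\in I),\qquad \delta(H)\le0\ \ (\delta\in\Sigma).$$

Let $H$ lie in the cone with $\mu(H)\ge0$. In rows $7$ and $8$ we have $2\mu(H)=h_4+(\beta_1+4\beta_2+3\beta_3)(H)$, so $H=0$. In rows $0,0',1$ we have $\mu(H)=h_3$, so $h_3=0$. In rows $2$ to $6$ we have $\mu(H)=h_4+\gamma(H)$, where $\gamma$ is the first root of $\Sigma$, so $h_4=\gamma(H)=0$. By \eqref{pair}, the inequalities then force the other coordinates to vanish, in this order:
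\begin{center}
\begin{tabular}{c|c|c|c|c|c|c}
row&$0$&$0'$&$1$&$2,3$&$4,5$&$6$\\\hline
&$h_4,h_1,h_2$&$h_1,h_4,h_2$&$h_2,h_1,h_4$&$h_2,h_1,h_3$&$h_3,h_1,h_2$&$h_1,h_2,h_3$
\end{tabular}
\end{center}
For $h_1$ in row $0$, use $(2\beta_1+\beta_2)(H)=3h_1$. For $h_1$ in row $6$, use $h_1=2(h_2-h_3)=-2\cdot(0011)(H)$.
\end{proof}

\subsection{The Unfolding}

Put $\psi_N=\psi_{0100}\psi'$ and $W_\varphi(g)=\int_{[N]}\varphi(ng)\psi_N(n)\,dn$. All nondegenerate characters of $[N]$ are conjugate, so $W_\varphi$ is not identically zero on $\pi$.

\begin{theorem}\label{unfold}
For $\re s$ large,
$$I(\varphi,\theta,f_s)=\int_{N(\A)\bs G(\A)}W_\varphi(g)\,\Theta_3(g)\,f_s^*(g)\,dg .$$
\end{theorem}

\begin{proof}
Unfolding $\mathcal E$ gives $I_0$, and the right side is $I_8$. We show that $I_0=I_1=\dots=I_8$. Lemma~\ref{conv} justifies each rearrangement. By cuspidality, a summand of $K_i$ contributes zero if it is left invariant under $R_i(F)$ and under $U_J(\A)$ for some proper $J$.

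\medskip\noindent\textbf{Step 1: $I_0=I_1$.} Insert Lemma~\ref{expand}. The first two terms contribute zero, because they lead to functions invariant under $U(\A)$ and $U_{234}(\A)$.

\medskip\noindent\textbf{Step 2: $I_{2j-1}=I_{2j}$ for $j=1,2,3$.} We have $R_{2j-1}=R'Y_j$, where $R'$ is $L_{14}^\Sigma U_{134}$, $L_1^\Sigma U_{12}$, $T^\Sigma U_3$ respectively. We also have $R_{2j}=(w_j^{-1}R'w_j)Y_j'$. By Lemma~\ref{steps},
$$I_{2j-1}=\int_{R'(F)\bs G(\A)}\varphi(g)\Theta_j(w_j^{-1}g)f_{j-1}(g)\,dg .$$
Replace $g$ by $w_jg$. Since $\varphi$ and $\Theta_j$ are invariant under $Y_j'(F)$, summing over this group gives $I_{2j}$.

\medskip\noindent\textbf{Step 3: $I_2=I_3$ and $I_4=I_5$.} The function $\Phi_1$ is invariant under $U_{134}(\A)$. Expand it along $Y_1'=U_{13}/U_{134}$. The constant term and $\Theta_1$ are both invariant under $U_{123}(\A)$, so this term contributes zero. The group $SL_2(E)$ attached to $\beta_3$ is transitive on the nontrivial characters. The character $\psi_{0001}$ has stabilizer $R_3$ and coefficient $f_1$. Hence $I_2=I_3$.

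Likewise $\Phi_2$ is $(U_{12},\psi_{0001})$-equivariant, and we expand it along $Y_2'=U_2/U_{12}$. The constant term and $\Theta_2$ are invariant under $U_{234}(\A)$. The group $SL_2(F)$ attached to $\beta_2$ is transitive on the other terms. The character $\psi_{1000}$ has stabilizer $R_5$ and coefficient $f_2$. Hence $I_4=I_5$.

\medskip\noindent\textbf{Step 4: $I_6=I_7$.} The function $\Phi_3$ is $(U_{34}N_{0011},\psi_{1000}\psi_{0011})$-equivariant. Expand it along $N_{0010}$. The group $N_{0001}(F)$ permutes the terms simply transitively, so $\Phi_3(g)=\sum_{x\in N_{0001}(F)}f_3(xg)$. Therefore
$$I_6=\int_{(T^\Sigma U_4)(F)\bs G(\A)}\varphi\,\Theta_3f_3\,dg .$$
Replace $g$ by $w_4g$, use $\Theta_3(w_4g)=\Theta_3(g)$, and sum over $Y_4'(F)$. This gives $I_7$.

\medskip\noindent\textbf{Step 5: $I_7=I_8$.} The function $\Phi_4$ is $(U_4,\psi_{1000}\psi_{0010})$-equivariant. Expand it along $N_{0001}$. The constant term and $\Theta_3$ are invariant under $U_{123}(\A)$. The other terms are the translates of $f_4$ by $R_8(F)\bs R_7(F)\cong E^\times$.
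\end{proof}

From now on we treat $F_\infty$ as a single place. Uniqueness at the finite places shows that $W_\varphi$ and $\Theta_3$ factor for pure tensors. Hence $I(\varphi,\theta,f_s)=\prod_vZ_v$, where
$$Z_v=\int_{N(F_v)\bs G(F_v)}W_v(g)\Theta_v(g)f_{s,v}^*(g)\,dg .$$

\section{The Unramified Computations}

Let $v$ be a finite place at which all data are unramified and (M3) holds. We drop $v$ from the notation. Let $p$ be a uniformizer and $q$ the size of the residue field. The functions $W,\Theta,f_s$ are spherical and take the value $1$ at the identity. Put $\chi_F=\chi|_{F^\times}$, $\chi_a(z)=\chi(z^2/\bar z)$ and $\chi_b(z)=\chi(z\bar z)$. Define $b(s,\chi)=b_1b_2$, where
\begin{align*}
b_1&=L_E(s+1,\chi_a)L_E(s+2,\chi_a)L_E(2s+1,\chi_b)L_F(2s+2,\chi_F),\\
b_2&=L_F(2s,\chi_F)L_E(3s,\chi^3)L_F(4s,\chi_F^2).
\end{align*}

For a dominant coweight $\lambda=\sum\lambda_i\omega_i^\vee$, let $V_\lambda$ be the corresponding representation of $\widehat G$. We take $V=V_{\omega_1^\vee}$. If $\sigma\lambda=\lambda$, we let $\sigma$ act on $V_\lambda$ fixing a highest weight vector. Let $t_\pi$ be the Satake parameter.

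If $v$ splits, write $\chi=(\chi_1,\chi_2)$ and $x_i=\chi_i(p)q^{-s}$. Then
$$L(s,\pi\times\chi)^{-1}=\det(1-x_1t_\pi|V)\det(1-x_2t_\pi|V^*).$$
If $v$ is inert, write $x_0=\chi(p)q^{-2s}$. Then $t_\pi\in\widehat G\sigma$ and $L(s,\pi\times\chi)^{-1}=\det(1-x_0t_\pi^2|V)$. At an inert place, $\lambda$ is always assumed to be $\sigma$-invariant.

Let $s_{a,b}$ be the Schur polynomial in three variables of the partition $(a+b,b,0)$. Let $c_a$ be the complete symmetric polynomial of degree $a$ in two variables. In the split case put
$$M_\lambda=(\lambda_4+1)(x_1x_2)^{3\lambda_4}\,c_{\lambda_2}(x_1x_2,x_1^2x_2^2)\,s_{\lambda_1,\lambda_3}(x_1,x_2^2,x_1^2x_2)\,s_{\lambda_6,\lambda_5}(x_2,x_1^2,x_1x_2^2).$$
In the inert case put $M_\lambda=0$ if $\lambda_4$ is odd, and otherwise
$$M_\lambda=(-1)^{\lambda_2}x_0^{3\lambda_4}\,c_{\lambda_2}(x_0,x_0^2)\,s_{\lambda_1,\lambda_3}(x_0,x_0^2,x_0^3).$$

\subsection{The Zeta Integral}

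\begin{proposition}\label{zeta}
For $\re s$ large, $Z=b_1^{-1}\sum_\lambda\tr(t_\pi|V_\lambda)M_\lambda$.
\end{proposition}

\begin{proof}
By the Iwasawa decomposition, $Z=\sum_\lambda(\delta_B^{-1}W\Theta f_s^*)(\lambda(p))$. The Casselman--Shalika formula \cite{CS} says that $W(\lambda(p))=\delta_B^{1/2}(\lambda(p))\tr(t_\pi|V_\lambda)$ for dominant $\lambda$, and that it vanishes otherwise. For this form of the formula at inert places, see \cite{GaH}. We compute the other two factors. Characters of $T$ refer to normalized induction.

\medskip\noindent\textbf{Step 1: The function $\Theta$.} By (M3), $\Pi$ embeds in the principal series of $\eta(\omega_2)|\omega_2|^2\delta_B^{-1/2}$. On $\beta_1^\vee$ this character is $\eta|\cdot|$. So the intertwining integral for $w[1]$ converges and is nonzero on the spherical vector. It leads to the character $\eta(\omega_4-\omega_2)|\omega_4|\delta_B^{-1/2}$, which is $\eta$ on $\beta_2^\vee$. The Jacquet integral for $\beta_2$ then gives an $(N,\psi_{0100})$-equivariant functional, again nonzero on the spherical vector. By uniqueness and the rank one formula,
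\begin{equation}\label{theta}
\Theta(\lambda(p))=q^{-\langle\omega_4,\lambda\rangle}\,\eta(p)^{\lambda_2+\lambda_4}\sum_{j=0}^{\lambda_4}\eta(p)^j .
\end{equation}

\noindent\textbf{Step 2: The function $f_s^*$.} We have $w=w[32]\,w[1434]$, and $w[1434]$ is the longest element of $L_{134}$. So $f_s^*$ is obtained from $f_s$ by two rank one intertwining integrals, followed by the Jacquet integral of $L_{134}$.

The character of $f_s$ is $\chi_a|\cdot|_E^{s+1}$ on $\beta_3^\vee$, and is the inverse of the absolute value on the other simple coroots. The two intertwining integrals therefore contribute
$$\frac{L_E(s+1,\chi_a)}{L_E(s+2,\chi_a)}\cdot\frac{L_F(2s+1,\chi_F)}{L_F(2s+2,\chi_F)}.$$
The resulting character $\kappa$ is $\chi_F|\cdot|^{2s}$, $\chi_a^\sigma|\cdot|_E^s$, $\chi_a|\cdot|_E^s$ on $\beta_1^\vee,\beta_3^\vee,\beta_4^\vee$. The value of the Jacquet integral at the identity is thus the inverse of
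$$L_F(2s+1,\chi_F)L_E(s+1,\chi_a)^2L_E(2s+1,\chi_b).$$
Hence $f_s^*(1)=b_1^{-1}$. The two reflections carry $2\omega_3-\omega_5$ to $2\alpha_1+2\alpha_2+2\alpha_3+3\alpha_4+3\alpha_5+\alpha_6$, and they carry $|m|_E^2\delta_B^{-1/2}$ to $|\omega_4|^{-1}$. At a split place, the values of $\kappa|\omega_4|$ at $\omega_1^\vee(p),\dots,\omega_6^\vee(p)$ are therefore
\begin{equation}\label{top}
x_1^2x_2,\quad x_1^2x_2^2,\quad x_1^2x_2^3,\quad x_1^3x_2^3,\quad x_1^3x_2^2,\quad x_1x_2^2 .
\end{equation}
At an inert place, its values on invariant coweights are obtained by putting $x_1=x_2=x_0^{1/2}$.

Now apply the Casselman--Shalika formula to $L_{134}$, which has type $A_1\times\Res_{E/F}A_2$. It expresses $b_1|\omega_4|\delta_B^{-1/2}f_s^*$ at $\lambda(p)$ as a product of Schur polynomials whose highest terms are given by \eqref{top}. This product is $M_\lambda$ without the factor $\lambda_4+1$ in the split case, and without the sign and the parity condition in the inert case. These missing factors are supplied by \eqref{theta}.
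\end{proof}

\subsection{The Local $L$-function}

Let $J=\C^3\oplus O_1\oplus O_2\oplus O_3$ be the complex Albert algebra. Here the $O_i$ are the three $8$-dimensional representations of $D=\mathrm{Spin}_8$. They have quadratic forms $n$, with polarizations $(\,,)$, and triality products $O_i\times O_j\to O_k$. We write the products commutatively, so that $z(zz')=n(z)z'$. The group $\widehat G$ is the stabilizer of the cubic form
$$\mathcal N(x)=a_1a_2a_3-\sum a_in(u_i)+(u_1u_2,u_3),\qquad x=(a_i;u_i).$$
Write $y=(b_i;v_i)\in J^*$, with $\langle x,y\rangle=\sum a_ib_i+\sum(u_i,v_i)$. In this subsection and in Section~\ref{sym}, the $b_i$ in formulas for $y$ denote these coordinates. The formula $x^\#=(a_ja_k-n(u_i);\ u_ju_k-a_iu_i)$ defines equivariant maps $J\to J^*$ and $J^*\to J$. Let $\times$ be the polarization of $\#$. We identify $V$ with the space of linear functions on $J$.

Let $\widehat N$ be the standard maximal unipotent subgroup of $\widehat G$, and put $\mathcal B=\C[J\oplus J^*]^{\widehat N}$. This algebra contains the following elements.
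\begin{itemize}
\item The invariants $\mathcal N(x)$, $\mathcal N(y)$, $\langle x,y\rangle$ and $\langle y^\#,x^\#\rangle$.
\item The functions $p_1(x,y)=\langle\mathsf ex,y\rangle$ and $p_2(x,y)=p_1(y^\#,x^\#)$, of weight $\omega_2^\vee$. Here $\mathsf e$ is a highest root vector.
\item Evaluate the three highest weight vectors of $V$ on $x$, $y^\#$ and $y\times x^\#$. This gives the three rows of a $3\times3$ matrix. Its minors $d_i,d_{ij},d_{123}$ in the first one, two and three columns have weights $\omega_1^\vee,\omega_3^\vee,\omega_4^\vee$.
\item The analogous minors $d_i',d_{ij}',d_{123}'$ formed from $y$, $x^\#$ and $x\times y^\#$. They have weights $\omega_6^\vee,\omega_5^\vee,\omega_4^\vee$.
\end{itemize}
The corresponding minors of a generic matrix generate the factorial algebra
$$\mathcal F=\C[d_i,d_{ij},d_{123}]/(d_1d_{23}-d_2d_{13}+d_3d_{12}).$$
Its piece $\mathcal F_{a,b,c}$, of degrees $a,b,c$ in the minors of the three sizes, is the representation of $GL_3$ of highest weight $(a+b+c,b+c,c)$. Let $\mathcal I$ be a polynomial ring in four variables, which we map to the four invariants. The next statement is proved in Section~\ref{sym}.

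\begin{proposition}\label{cov}
The map $\mathcal A:=\mathcal I\otimes\C[p_1,p_2]\otimes\mathcal F\otimes\mathcal F\to\mathcal B$ is an isomorphism.
\end{proposition}

\begin{proposition}\label{Lside}
We have
$$L(s,\pi\times\chi)=L_F(2s,\chi_F)L_E(3s,\chi^3)L_F(4s,\chi_F^2)\sum_\lambda\tr(t_\pi|V_\lambda)M_\lambda .$$
\end{proposition}

\begin{proof}
The $L$-factor is the graded trace of $t_\pi$ on $\C[J\oplus J^*]=\bigoplus V_\lambda\otimes\mathcal B_\lambda$. By Proposition~\ref{cov},
$$\mathcal B_\lambda=\mathcal I\otimes\C[p_1,p_2]_{\lambda_2}\otimes\bigoplus_{c+c'=\lambda_4}\mathcal F_{\lambda_1,\lambda_3,c}\otimes\mathcal F_{\lambda_6,\lambda_5,c'} .$$
At a split place we need the bigraded dimension of this space. The invariants have bidegrees $(3,0),(0,3),(1,1),(2,2)$, and they give the three abelian factors. The $p_i$ have bidegrees $(1,1),(2,2)$. The rows of the first matrix have bidegrees $(1,0),(0,2),(2,1)$, and those of the second have the transposed bidegrees. This gives $M_\lambda$.

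At an inert place we need the trace of $\sigma$, with degree $k$ weighted by $x_0^{k/2}$. We have $\sigma(x,y)=(\phi^{-1}y,\phi x)$, where $\phi:J\to J^*$ intertwines $g$ with $\sigma(g)$. By Schur's lemma $\phi$ is symmetric or alternating, and it is symmetric since $27$ is odd. Rescaling $\phi$ does not change the trace, so we may assume $\mathcal N\circ\phi=\mathcal N$. Then $\sigma$ preserves $\langle x,y\rangle$ and commutes with $\#$.

Thus $\sigma$ fixes two of the invariants and interchanges the two cubic ones. Its trace on $\mathcal I$ is $\big((1-x_0)(1-x_0^2)(1-x_0^3)\big)^{-1}$, as required. The pinned automorphism of $E_6$ fixes $\mathsf e$. Hence
$$p_1(\sigma(x,y))=\langle x,\mathsf ey\rangle=-p_1(x,y),$$
and likewise $\sigma p_2=-p_2$. Finally $\sigma$ interchanges the two copies of $\mathcal F$. Only the summand with $c=c'$ contributes to the trace, and it contributes $x_0^{6c}s_{\lambda_1,\lambda_3}(x_0,x_0^2,x_0^3)$. This again gives $M_\lambda$.
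\end{proof}

\subsection{Comparison}

Propositions~\ref{zeta} and~\ref{Lside} contain the same series. We conclude:

\begin{theorem}\label{unram}
For unramified data, at a split or an inert place, $Z_v=L_v(s,\pi\times\chi)/b_v(s,\chi)$.
\end{theorem}

\subsection{Decomposition of the Symmetric Algebra}\label{sym}

We now prove Proposition~\ref{cov}. Algebras of this kind, and their relation to generic stabilizers, were studied by Panyushev \cite{Pa}. We need the explicit generators above, so we argue directly. Put $\Delta=d_1d_1'p_1$. The algebra $\mathcal A$ is factorial of dimension $18$, and the three factors of $\Delta$ are prime in it.

\medskip\noindent\textbf{Step 1: A slice.} For $\{i,j,k\}=\{1,2,3\}$ and $z\in O_k$, let $\mathsf e_{ij}(z)$ be the element of the Lie algebra of $\widehat G$ which moves $a_i,u_k,u_j$ by $(z,u_k),\,a_jz,\,zu_i$ respectively. The elements with $i<j$ generate a $24$-dimensional unipotent group $\widehat N'$. The group $\widehat N$ is the semidirect product of $\widehat N'$ with a maximal unipotent subgroup of $D$.

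We have $\mathsf e=\mathsf e_{13}(e)$ for a highest weight vector $e\in O_2$. So
$$d_1=a_3,\qquad d_1'=b_1,\qquad p_1=b_1(e,u_2)+a_3(e,v_2)+(eu_1,v_3).$$
For $z$ in $O_1$ or $O_3$, let $z[1],z[2]$ be its pairings with the two highest weight vectors, and put $z\wedge z'=z[1]z'[2]-z[2]z'[1]$. The columns of our two matrices are given by the forms $a_3,u_1[1],u_1[2]$ and $b_1,v_3[1],v_3[2]$.

If $a_3b_1\ne0$, there is a unique element of $\widehat N'$ which brings $(x,y)$ to the form
$$x=(a_i;\,0,0,u),\qquad y=(b_i;\,z,v,0).$$
Choose a lowest weight vector $e'\in O_2$ with $(e,e')=1$. If also $v_+=(e,v)\ne0$, a unique element of the unipotent radical of the stabilizer of $\C e$ in $D$ brings $v$ to the form $v_+e'+v_-e$. What remains of $\widehat N$ is a maximal unipotent subgroup $N_0$ of $\mathrm{Spin}_6=SL_4$. Therefore
\begin{equation}\label{slice}
\mathcal B[\Delta^{-1}]=\C[a_3^{\pm1},b_1^{\pm1},v_+^{\pm1},a_1,a_2,b_2,b_3,v_-]\otimes\C[u,z]^{N_0}.
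\end{equation}

Put $z^-=e'(ez)$ and $u^-=e'(eu)$. The pair $(u,z)$ is equivalent to the two vectors $z^-,e'u$ in $e'O_3\cong\C^4$, together with the two vectors $u^-,e'z$ in $e'O_1$. These two spaces are dual under $(z',u')\mapsto(ez',u')$. By classical invariant theory \cite{Ho}, the $N_0$-invariants of two vectors and two covectors form a polynomial ring, generated by the four contractions and the six leading minors. Here these are
\begin{equation}\label{ten}
n(u),\ n(z),\ (u,ez),\ (u,e'z);\qquad z[1],\ (e'u)[1],\ z\wedge e'u;\qquad u[1],\ (e'z)[1],\ u\wedge e'z .
\end{equation}

\noindent\textbf{Step 2: Inverting $\Delta$.} On the slice, the two matrices are
$$\begin{pmatrix}a_3&0\\ b_1b_2&-b_1z\\ a_3(a_1b_1+a_2b_2)&-a_3(vu+a_2z)\end{pmatrix},\qquad
\begin{pmatrix}b_1&0\\ a_2a_3&-a_3u\\ b_1(a_2b_2+a_3b_3)-a_3n(v)&-a_3vz-b_1b_2u\end{pmatrix},$$
where a vector in the second column stands for its coordinates $[1]$ and $[2]$. The other generators are
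\begin{gather*}
p_1=a_3v_+,\qquad p_2=a_3b_1(u,ez)-a_2a_3b_2v_+,\qquad \langle x,y\rangle=\textstyle\sum a_ib_i,\\
\mathcal N(x)=a_3(a_1a_2-n(u)),\qquad \mathcal N(y)=b_1(b_2b_3-n(z))-b_2n(v),\\
\langle y^\#,x^\#\rangle=a_2a_3(b_2b_3-n(z))+a_1a_3(b_1b_3-n(v))+b_1b_2(a_1a_2-n(u))-a_3(u,vz).
\end{gather*}
The image of $\mathcal A[\Delta^{-1}]$ contains $a_3^{\pm1}$, $b_1^{\pm1}$ and $v_+^{\pm1}$. From
$$d_2,\quad d_2',\quad d_3,\quad \langle x,y\rangle,\quad d_3',\quad \mathcal N(x),\quad \mathcal N(y),\quad p_2,\quad \langle y^\#,x^\#\rangle$$
we obtain in turn $b_2$, $a_2$, $a_1$, $b_3$, $n(v)=v_+v_-$, $n(u)$, $n(z)$, $(u,ez)$ and $(u,e'z)$. The spaces $eO_3$ and $eO_1$ are isotropic and contain the two highest weight vectors, so $(eu)[i]=(ez)[i]=0$. The minors $d_{12},d_{13},d_{123}$ and $d_{12}',d_{13}',d_{123}'$ now give the last six functions in \eqref{ten}.

Thus $\mathcal A[\Delta^{-1}]$ maps onto \eqref{slice}. Both are domains of dimension $18$, so the map is an isomorphism. Hence $\mathcal A\subset\mathcal B\subset\mathcal A[\Delta^{-1}]$.

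\medskip\noindent\textbf{Step 3: A generic orbit.} Take $x=(a_i;0)$ and $y=(b_i;0)$ with the products $a_ib_i$ nonzero and distinct. A Vandermonde determinant shows that $x,y^\#,y\times x^\#$ span $J^D=\C^3$, and similarly for $J^*$. So the stabilizer of $(x,y)$ is $D$. Its normalizer $D'$ is an extension of $S_3$ by the product of $D$ and a two-dimensional torus. The $D'$-orbit of $(x,y)$ is closed, so its $\widehat G$-orbit is closed by Luna's criterion \cite{Lu}. Consequently $\mathcal B$ maps onto $\mathcal B_0=\C[\widehat G/D]^{\widehat N}$.

Let $\mathcal A_0\cong\C[p_1,p_2]\otimes\mathcal F\otimes\mathcal F$ be obtained from $\mathcal A$ by specializing the four invariants at $(x,y)$. The function $\Delta$ is not identically zero on the orbit, and $\mathcal A_0[\Delta^{-1}]$ maps onto $\mathcal B_0[\Delta^{-1}]$. The first is a domain of dimension $14$, and the second has dimension at least $50-36=14$. So $\mathcal A_0\subset\mathcal B_0\subset\mathcal A_0[\Delta^{-1}]$.

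The group $D'$ acts on $\mathcal B_0$ by right translation and preserves the weights. The spans of the $d_i$, of the $d_i'$ and of the $p_i$ correspond to the full spaces of $D$-fixed vectors in $J$, in $J^*$ and in the coadjoint representation. These have dimensions $3,3,2$, and each is irreducible under $D'$. The larger minors are formed from bases of $J^D$ and $(J^*)^D$. So $D'$ preserves $\mathcal A_0$.

It follows that $D'$ permutes the primes of $\mathcal A_0$ which occur in denominators of elements of $\mathcal B_0$. These primes are among $d_1,d_1',p_1$, which have distinct weights. Any one of them would thus span a $D'$-stable line, and there is no such line. Hence $\mathcal B_0=\mathcal A_0$.

\medskip\noindent\textbf{Step 4: Completing the proof.} Write an element of $\mathcal B$ in lowest terms as $a/d$ with $a,d\in\mathcal A$. Suppose that $d$ has a prime factor $d_0$. Then $d_0\in\{d_1,d_1',p_1\}$ and $d_0\nmid a$. The values of the invariants at the points of Step 3 are Zariski dense in $\C^4$. So we can choose such a point with $d_0\nmid a$ in $\mathcal A_0$. This contradicts $\mathcal B_0=\mathcal A_0$, and Proposition~\ref{cov} follows. \qed

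\section{The Analytic Properties}\label{last}

\subsection{The Remaining Places}

Let $v$ be a finite place or $\infty$. In this subsection we write $G$ for $G(F_v)$, and similarly for other groups. Put $\mathcal V=\pi_v\otimes\Pi_v$. For $v=\infty$ this means the completed tensor product of the smooth representations. The group $G\times G$ acts on $\mathcal V$, and $G$ acts diagonally. Let $\ell$ be the product of the two functionals which define $W_v$ and $\Theta_v$. For $\xi\in\mathcal V$ the local integral is
$$Z_v(\xi,f_s)=\int_{N\bs G}\ell(g\xi)f_s^*(g)\,dg=\int_{(wNw^{-1}\cap P)\bs G}\ell(w^{-1}g\xi)f_s(g)\,dg .$$

\begin{lemma}\label{locconv}
The second integral converges absolutely in a right half-plane independent of the data, and is continuous in $\xi$. If $v$ is finite and $f_s$ is a flat section, it is rational in $q^{-s}$.
\end{lemma}

\begin{proof}
The function $\ell(tk\xi)$ has uniform moderate growth in $t\in T$. Its equivariance under $N\times1$ makes it decay rapidly, or vanish, when some $|\alpha_i(t)|$ is large. The intertwining integral of $|f_s|$ attached to $w$ is bounded by a fixed character times $|\mu(t)|^{2\re s}$, where $\mu=1331$. All coefficients of $\mu$ are positive, and the first assertion follows.

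Let $v$ be finite. Each of $W_v,\Theta_v,f_s^*$ comes from an $N$-eigenfunctional on an admissible representation, defined over $\C(q^{-s})$ in the last case. The Jacquet modules are admissible. So, as in \cite[\S6]{CS}, each function satisfies a linear recurrence along every fundamental coweight over $F_v$ once the corresponding root is small, uniformly in the other coordinates. The same is true of their product, and its sum over the torus is rational.
\end{proof}

\begin{proposition}\label{nonzero}
For every $s_0\in\C$ there are finitely many $\xi_j\in\mathcal V$ and entire sections $f_{j,s}$ such that $\sum_jZ_v(\xi_j,f_{j,s})$ extends to an entire function which is nonzero at $s_0$.
\end{proposition}

\begin{proof}
Put $P_i=P\cap u_iR_iu_i^{-1}$ for $0\le i\le8$. Then $P=P_0\supset P_1\supset\dots\supset P_8=wNw^{-1}\cap P$. Integration in stages gives
$$Z_v(\xi,f_s)=\int_{P_i\bs G}\Lambda_i(g\xi)f_s(g)\,dg .$$
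Here $\Lambda_8(\xi)=\ell(w^{-1}\xi)$, and $\Lambda_{i-1}(\xi)$ is the integral of $\Lambda_i(h\xi)\chi(m(h))|m(h)|_E^s$ over $h\in P_i\bs P_{i-1}$, against a positive density independent of $s$.

For $\re s$ large, the integral over $P_8\bs P_i$ which defines $\Lambda_i$ converges absolutely for every $\xi$. This follows from Lemma~\ref{locconv}, because $\xi$ is a finite sum of convolutions by functions in $C_c^\infty(G)$ \cite{DM}. For $v=\infty$ the absolute integral is then a finite lower semicontinuous seminorm on a Fr\'echet space, so $\Lambda_i$ is continuous.

Consider the following normal subgroups of $R_{i-1}$, each with a character and with a factor of $\mathcal V$ on which it is to act.
\begin{center}\small
\begin{tabular}{c|cccccccc}
$i$&1&2&3&4&5&6&7&8\\\hline
group&$A_0$&$A_0X_1$&$U_{123}$&$A_1X_2$&$U_{234}$&$A_2X_3$&$U_4$&$N$\\
character&$\psi_{1242}$&$\psi_{1242}$&$\psi_{0001}^{-1}$&$\psi_{1220}$&$\psi_{1000}^{-1}$&$\psi_{0120}$&$(\psi_{1000}\psi_{0100}\psi_{0011})^{-1}$&$\psi_N^{-1}$\\
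factor&$\Pi_v$&$\Pi_v$&$\pi_v$&$\Pi_v$&$\pi_v$&$\Pi_v$&$\pi_v$&$\pi_v$
\end{tabular}
\end{center}
Let $(C_i,\epsilon_i)$ be the conjugate of the $i$-th pair by $u_{i-1}$. The stabilizers computed in the proof of Theorem~\ref{unfold} show that $P_i$ is the stabilizer of $\epsilon_i$ in $P_{i-1}$.

We claim that $\Lambda_i$ is $(C_i,\epsilon_i)$-equivariant. For $i\ne3$ this holds already for $\Lambda_8$. On $\Pi_v$ it follows from the proof of Lemma~\ref{steps}. On $\pi_v$ it holds because $w_4$ normalizes $U_4$ and $w_3w_4$ normalizes $U_{234}$. The property passes to $\Lambda_i$ because $P_i$ fixes $\epsilon_i$.

For $i=3$, conjugate all groups by $u_6^{-1}$. Then $P_6$ contains $N_{0001}$, so $\Lambda_6$ is invariant under the diagonal $N_{0001}$. From $\Lambda_8$ it inherits invariance under $1\times U_{123}$, and $\psi_{0011}^{-1}$-equivariance under $(U_{123}\cap U_4)\times1$. It is therefore $\psi_{0011}^{-1}$-equivariant under all of $U_{123}\times1$. The element $w_2w_3$ normalizes $U_{123}$ and takes $0011$ to $0001$. So $\Lambda_6$ is $(C_3,\epsilon_3)$-equivariant, and then so is $\Lambda_3$. This proves the claim.

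Next we show that for each $\xi'$ there is a $\xi$, independent of $s$, with
\begin{equation}\label{down}
\Lambda_{i-1}(\xi)=c(s)\Lambda_i(\xi'),\qquad c\text{ entire},\quad c(s_0)\ne0 .
\end{equation}
Put $\epsilon^h(x)=\epsilon_i(hxh^{-1})$. The map $h\mapsto\epsilon^h$ identifies $P_i\bs P_{i-1}$ with a locally closed submanifold of the character group of $C_i$. Choose a small local section $\mathcal Y\subset P_{i-1}$ through $1$, and a function $\phi\in C_c^\infty(\mathcal Y)$. Choose a smooth, compactly supported, $\mathcal V$-valued function $\Xi$ on the character group, such that $\Xi(\epsilon^y)=\phi(y)y^{-1}\xi'$ for $y\in\mathcal Y$ and $\Xi=0$ on the rest of the orbit.

By Fourier inversion $\Xi(\epsilon)=\int\epsilon(x)\Xi^\vee(x)\,dx$. Here $\Xi^\vee$ is a Schwartz function on the abelianization of $C_i$, which we lift to $C_i$ by a polynomial section. Put $\xi=\int x\cdot\Xi^\vee(x)\,dx$. This converges by moderate growth. The claim gives $\Lambda_i(h\xi)=\Lambda_i(h\,\Xi(\epsilon^h))$ for $h\in P_{i-1}$. So \eqref{down} holds with $c(s)=\int_{\mathcal Y}\phi(y)\chi(m(y))|m(y)|_E^s\,dy$, which is nonzero at $s_0$ for a suitable $\phi$.

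Start from a vector with $\Lambda_8(\xi')=1$ and apply \eqref{down} eight times. We obtain $\xi$ such that $\Lambda_0(\xi)$ is entire and nonzero at $s_0$. Let $U^-$ be opposite to $U$. By \cite{DM} we can write $\xi=\sum_j\int_{U^-}\phi_j(u)u\xi_j\,du$ with $\phi_j\in C_c^\infty(U^-)$. Let $f_{j,s}$ be the section supported on $PU^-$ whose restriction to $U^-$ is $\phi_j$. Then $\sum_jZ_v(\xi_j,f_{j,s})=\Lambda_0(\xi)$.
\end{proof}

\subsection{The Poles of the Eisenstein Series}

We use three results of Langlands; see \cite[\S7]{La2} and \cite[I.4.11 and Chapter VI]{MW}. Eisenstein series with square-integrable data are holomorphic on the unitary axis. An automorphic form is square-integrable if its cuspidal exponents are strictly negative. The cuspidal exponents of a square-integrable form are real modulo the centre. Exponents are normalized, and are regarded as complex linear forms in $H$.

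\begin{lemma}\label{poles}
Every pole of $\mathcal E(g,f_s)$ in $\re s\ge1/2$ lies in $(1/2,3]$.
\end{lemma}

\begin{proof}
Only a pole at $s=z+1/2$ with $\re z>0$ and $z\notin\mathbb R$ has to be excluded. By continuity we may assume that $f_s$ is finite under a maximal compact subgroup. The leading Laurent coefficient is a nonzero automorphic form $\mathcal E_0$ with cuspidal support on $B$. Put $\omega=\omega_3+\omega_5$. The identity term of the constant term of $\mathcal E$ is entire. So every exponent of $\mathcal E_0$ has the form $\kappa=w'(z\omega-\rho_M)$, where $w'\ne1$ and $w'\beta_i>0$ for $i=1,2,4$.

Let $\nu$ be the dominant weight nearest to $\re\kappa$. Then $\re\kappa=\nu-\sum_{i\in I}c_i\beta_i$, with $c_i>0$ and $(\nu,\beta_i)=0$ for $i\in I$. Choose $\kappa$ with $|\nu|$ maximal, and then with $I$ minimal.

Let $\kappa'$ be an exponent with the same restriction as $\kappa$ to the centre of $L_I$. Then $(\nu',\nu)\ge(\re\kappa',\nu)=|\nu|^2$, so $\nu'=\nu$. It follows that $I'\subset I$, and hence $I'=I$. Thus the corresponding component of the constant term of $\mathcal E_0$ along $Q_I$ is square-integrable on $L_I(F)\bs L_I(\A)^1$. Its exponents are real, so $(w'\omega,\beta_i)=0$ for $i\in I$.

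We conclude that $(\nu,w'\omega)=(\re\kappa,w'\omega)=\re z\,|\omega|^2$. Since $(w'\rho_M,\nu)\ge0$, we also have
$$|\nu|^2=(\re\kappa,\nu)\le\re z\,(w'\omega,\nu)=(\re z)^2|\omega|^2 .$$
These two relations give $\nu=(\re z)\,w'\omega$. So $w'\omega$ is dominant, which forces $w'=1$. This is a contradiction.
\end{proof}

\subsection{Proof of Theorem~\ref{main}}

Let $S$ contain $\infty$ and all places excluded in Section~4, and take spherical data outside $S$. Theorems~\ref{unfold} and~\ref{unram} give, for $\re s$ large,
\begin{equation}\label{basic}
b^S(s,\chi)\,I(\xi,f_s)=L^S(s,\pi\times\chi)\prod_{v\in S}Z_v(\xi_v,f_{s,v}).
\end{equation}
Multiplication maps $\pi\otimes\Pi$ continuously to the rapidly decreasing functions. So the definition of $I$, its meromorphic continuation and \eqref{basic} all extend to the completed tensor product at $\infty$.

By Proposition~\ref{nonzero}, the $L$-function is a finite sum of functions $b^S(s,\chi)I(\xi,f_s)$, divided by an entire function which is nonzero at any prescribed point. This proves (a). The function $b^S(s,\chi)$ has no pole in $\re s\ge1/2$ except possibly at $1/2$. So (b) follows from Lemma~\ref{poles}. Moreover, if we fix the data at the other places of $S$, then \eqref{basic} shows that every $Z_v(\xi_v,f_{s,v})$ is meromorphic on $\C$.

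It remains to prove (c). The standard intertwining operator $\mathcal M=\otimes\mathcal M_v$ maps $I(s,\chi)$ to $I(1-s,\chi^*)$, and $\mathcal E(g,f_s)=\mathcal E(g,\mathcal Mf_s)$. On a spherical vector, $\mathcal M_v$ acts by a product over the roots of $U$ of factors $L(c,\tau)/L(c+1,\tau)$. The characters $\tau$ and the arguments $c$ are as follows.
\begin{center}
\begin{tabular}{l|c|l}
roots&$\tau$&$c$\\\hline
$n_3=1$&$\chi_a$&$s+1,\ s,\ s,\ s-1,\ s-1,\ s-2$\\
$n_3=2$, long&$\chi_F$&$2s+1,\ 2s,\ 2s-1,\ 2s-1,\ 2s-2,\ 2s-3$\\
$n_3=2$, short&$\chi_b$&$2s,\ 2s-1,\ 2s-2$\\
$n_3=3$&$\chi^3$&$3s-1,\ 3s-2$\\
$n_3=4$&$\chi_F^2$&$4s-1,\ 4s-2,\ 4s-3$
\end{tabular}
\end{center}
Write the seven factors of $b(s,\chi)$ as $L(js+k,\tau)$. The product telescopes to
$$b_v(s,\chi)^{-1}\prod L_v(js+1-j-k,\tau).$$
Using Tate's $\gamma$-factors, put $\mathcal M_v^*=\prod\gamma(js+1-j-k,\tau_v,\psi_v)\cdot\mathcal M_v$. The functional equations of the seven Hecke $L$-functions then give
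$$b^S(s,\chi)\,\mathcal E(g,f_s)=b^S(1-s,\chi^*)\,\mathcal E(g,f'_{1-s}),$$
where $f'_{1-s}$ is $\mathcal M_v^*f_{s,v}$ at $v\in S$ and is the normalized spherical vector elsewhere. Applying \eqref{basic} to both sides, we get
$$L^S(s,\pi\times\chi)\prod_{v\in S}Z_v(\xi_v,f_{s,v})=L^S(1-s,\pi\times\chi^*)\prod_{v\in S}Z_v(\xi_v,\mathcal M_v^*f_{s,v}).$$
Each side is a nonzero product of local bilinear forms. So the local forms are proportional: there are meromorphic functions $\gamma_v$ such that, for all local data,
\begin{equation}\label{lfe}
Z_v(\xi_v,\mathcal M_v^*f_{s,v})=\gamma_v(s)\,Z_v(\xi_v,f_{s,v}).
\end{equation}
This identity involves $\pi$ only through $\pi_v$. For finite $v$ the factor $\gamma_v$ is rational in $q_v^{-s}$ by Lemma~\ref{locconv}. For unramified data it equals $L_v(1-s,\pi\times\chi^*)/L_v(s,\pi\times\chi)$ by Theorem~\ref{unram}. Cancelling the local integrals gives (c). \qed

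\end{document}
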